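\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\hf}{\frac12}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Th}{th}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[GRASSMANNIAN PHASE SPACES]{HARMONIC ANALYSIS ON GRASSMANNIAN PHASE SPACES:\\ THE WHOLE SPECTRUM, IN EVERY RANK}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
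We give an explicit Plancherel formula for $GL(p+q,\R)/GL(p,\R)\times GL(q,\R)$, for all $p\le q$ and all homogeneous Hermitian line bundles. It covers the continuous, discrete and mixed series, each representation occurring once. The eigenfunctions are absolutely convergent integrals of Whittaker functions, and the spectral density is elementary, with its exact constant. This extends to the whole spectrum, and to every rank, the norm formula found by Pevzner and Unterberger for the continuous spectrum when $p=1$. We also diagonalize the Berezin transform, which links the standard and antistandard symbols of operators on a real Grassmannian.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $1\le p\le q$ and $n=p+q$. The splittings of $\R^n$ into two subspaces of dimensions $p$ and $q$ make up a symmetric space $X$ of rank $p$, homogeneous under $GL(n,\R)$ as well as under $SL(n,\R)$. When $p=1$, it is the phase space of the projective pseudodifferential analysis of Pevzner and Unterberger. Their main theorem \cite[Theorem 3.2]{PU}, obtained by the square-root method, realizes the continuous part of $L^2(X)$ as the image of a Fourier integral $\mathcal A$, acting on functions on a cone which are invariant under a certain involution. It also gives the exact norm
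\[
\|\mathcal A\Phi\|^2=2\,\|\mathcal H\Phi\|^2,\qquad \mathcal H^2=\frac{\pi}{r\tanh\pi r},
\]
where $r$ is an Euler operator. The discrete part is left out, and the rank is one.

We remove both restrictions, and allow line bundles. The spectrum is parametrized by a set $\T$ of tempered representations $\pi$ of $GL(2p,\R)$; for the trivial bundle, these are the ones whose parameter is symplectic and multiplicity free. To each $\pi$ we attach an irreducible representation of $GL(n,\R)$ and a linear form on it, given by one absolutely convergent integral. The resulting Fourier transformation $F\mapsto\widehat F$ is onto, and satisfies (Theorem \ref{main})
\[
\|F\|^2=\int_\T\|\widehat F(\pi)\|^2\,d\nu(\pi).
\]
The density of $\nu$ is the modulus of a polynomial, times a product of hyperbolic tangents and cotangents. For the trivial bundle, it is the adjoint gamma factor which expresses the Plancherel density of $SO(p+1,p)$ \cite{HII}. The function $\mathcal H^{-2}$ is the continuous part of the case $p=1$.

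Let us say what was known. In rank one, the whole spectrum has been treated by means of spherical distributions: see van Dijk and Molchanov \cite{DM} and the references there. In any rank, the theorem of Delorme \cite{De} and of van den Ban and Schlichtkrull \cite{BS} decomposes the $L^2$ space of a reductive symmetric space. It takes as data the discrete series of smaller symmetric spaces together with their $L^2$ norms, which it does not evaluate. The discrete series of $X$ were described in terms of Arthur parameters by M\oe glin and Renard \cite{MR}, in agreement with the conjectures of Sakellaridis and Venkatesh \cite{SV}. Our point is therefore the exact formula, more than the list of representations. The closest result is that of Duhamel \cite{Du}, over non-Archimedean fields. He proved an explicit Plancherel formula for the Shalika model, and deduced the abstract decomposition of $L^2(X)$ when $p=q$. We know of no earlier formula of this kind over $\R$ in arbitrary rank.

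The general plan is due to Beuzart-Plessis \cite{BP}, who devised it for Galois pairs, and it is also Duhamel's. A function on $X$ is recovered from a Whittaker coefficient by repeated Fourier inversion (Section 1). This coefficient is the residue of a zeta integral, and a functional equation turns the residue into a singular limit on the tempered dual. We add three things to the plan. The singular limit is reduced to a product of simple poles by the identities of Schur and Cauchy (Section 2). A positivity argument gives both the invariance of the linear forms and the value of all phases, so that no uniqueness theorem for such forms is needed. Finally, the non-tempered case of unequal blocks is reached by analytic continuation in a twisting character (Section 3).

Section 4 returns to symbolic calculus. The operator which takes the antistandard symbol of an operator to its standard symbol was diagonalized for $p=1$ in \cite{DM}, and again, on the continuous part, in \cite[Corollary 2.4]{PU}. Molchanov \cite[\S3]{Mo} lists its spectral analysis among the main problems of para-Hermitian quantization, and records it as solved in rank one and for a rank two series. We show that, for all $p$ and $q$, it acts on each component of $L^2(X)$ by a standard gamma factor.

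The results on Whittaker functions which we borrow are stated in Section 1. One of them, the Archimedean Bump--Friedberg functional equation, comes from a recent preprint of Jin, Liu and Sun \cite{JLS}. The composition of symbols, also discussed in \cite{PU}, is not considered here.

\section{Whittaker functions, from $GL(2p,\R)$ to $GL(n,\R)$}

Set $G_l=GL(l,\R)$, $G=G_n$ and $m=q-p$. Characters of $\R^\times$ are applied to matrices through the determinant, so that $|g|=|\det g|$. A group whose Lie algebra is spanned by matrix units is given the right Haar measure which agrees, at the identity, with Lebesgue measure in the matrix entries. Quotients carry the quotient measures or densities.

Let $I=\{m+2,m+4,\dots,n\}$, and let $I'$ be its complement in $\{1,\dots,n\}$. Two indices have the same \emph{type} if they both lie in $I$, or both in $I'$. Let $H$ be the group of the $h\in G$ such that $h_{ij}=0$ when $i$ and $j$ have different types. We write $h=(h',h'')\in G_q\times G_p$, and denote by $H'$ the first factor. Then $X=H\backslash G$. For a subgroup $S$ of $G$, set $S_H=S\cap H$.

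Up to a character of $G$, which merely twists the decomposition, every unitary character of $H$ has the form
\[
\chi(h)=|h'|^{-i\tau}\,|h''|^{i\tau}\,\eta(h''),\qquad \tau\in\R,\quad \eta\in\{1,\sgn\}.
\]
We fix $\tau$ and $\eta$. The spaces $C_c^\infty(X,\chi)$ and $L^2(X,\chi)$ consist of functions such that $F(hg)=\chi(h)F(g)$, and $G$ acts on them by right translations.

Let $N$ be the upper unipotent subgroup of $G$, and $\psi(u)=\exp\big(2i\pi\sum_{j=m+1}^{n-1}u_{j,j+1}\big)$. This character of $N$ is trivial on $N_H$. For $F\in C_c^\infty(X,\chi)$, set
\begin{equation}\label{WF}
W_F(g)=\int_{N_H\backslash N}F(ug)\,\overline{\psi(u)}\,du .
\end{equation}
The integrand has compact support: indeed, $X$ is a conjugacy class of idempotent matrices, and the orbits of a unipotent group in a vector space are closed.

Let $B$ be the group of lower triangular matrices in $H$ whose rows $1,\dots,m$ and $n$ are those of the identity. Its right Haar measure $db$ is $\prod_{j=m+1}^{n-1}|b_{jj}|^{-\lceil (n-j)/2\rceil}$ times Lebesgue measure.

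\begin{lemma}\label{unfold}
If $W_F$ is integrable on $B$, then $F(1)=\int_BW_F(b)\,\overline{\chi(b)}\,db$.
\end{lemma}

\begin{proof}
For $l\ge m+2$, let $V_l$ be the group of matrices $u_l(x)$ which differ from the identity by a vector $x$ placed in column $l$, in those rows $i<l$ whose type is not that of $l$. The product $V_nV_{n-1}\cdots V_{m+2}$, with Lebesgue measure, is a section of $N_H\backslash N$. Set $F_n=F$ and
\[
F_j(g)=\int_{V_{j+1}}F_{j+1}(ug)\,\overline{\psi(u)}\,du\qquad(m<j<n),
\]
so that $F_{m+1}=W_F$.

Let $b_j(\xi)\in B$ have $\xi$ as its $j$th row, the other rows being those of the identity. Conjugation by $b_j(\xi)$ preserves each $V_l$ with $l>j$. It is trivial if $l$ has the type of $j$, and otherwise replaces $x_j$ by $\langle\xi,x\rangle$. The second case occurs for $\lceil(n-j)/2\rceil$ values of $l$, and affects $\psi$ only when $l=j+1$. Hence
\[
F_j(b_j(\xi)g)=\chi(b_j(\xi))\,|\xi_j|^{\lceil(n-j)/2\rceil}\int F_{j+1}(u_{j+1}(x)g)\,e^{-2i\pi\langle\xi,x\rangle}\,dx .
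\]
Fourier inversion expresses $F_{j+1}(g)$ as an integral over $\xi$ of $F_j(b_j(\xi)g)$. Iterate this, and note that the $j$th row of $b_{m+1}\cdots b_{n-1}$ is that of $b_j$. We obtain the formula as an iterated integral, and Fubini's theorem applies.
\end{proof}

Let $M\simeq G_{2p}$ be the lower right block of $G$. Set $L=H\cap M\simeq G_p\times G_p$, and let $N_M,N_L,B_M$ denote the evident intersections.

We call \emph{blocks} the characters $1,\sgn$ of $G_1$ and the self-dual discrete series representations $D_\kappa$ of $G_2$, of lowest weight $\kappa+1\ge2$. Write $\sigma[r]=\sigma\otimes|\cdot|^{ir}$. The irreducible tempered representations of $M$ are the unitarily induced representations
\[
\pi=\sigma_1[r_1]\times\dots\times\sigma_l[r_l],\qquad r\in\R^l,
\]
where $\sigma_j$ is a block of size $d_j$ and $\sum d_j=2p$. The factors are unique up to order. For each multiset of blocks we fix an ordering, and call the corresponding space $\R^l$ a \emph{sheet}. Let $|\pi|$ be the sum of the $|r_j|$ and of the indices $\kappa$ which occur. A function of $\pi$, smooth on each sheet, is \emph{moderate} if each of its $r$-derivatives is bounded by some power of $1+|\pi|$. It is a \emph{Schwartz function} if each derivative is $O((1+|\pi|)^{-R})$ for all $R$.

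Tensor operations refer to Langlands parameters. With $D_0=1\oplus\sgn$, one has
\[
D_\kappa\otimes D_{\kappa'}=D_{\kappa+\kappa'}\oplus D_{|\kappa-\kappa'|},\qquad \sgn\otimes D_\kappa=D_\kappa,\qquad \wedge^2D_\kappa=\sgn^{\kappa+1}.
\]
Gamma factors are multiplicative in direct sums, and $\gamma(s,\sigma[r])=\gamma(s+ir,\sigma)$. With $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$, $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$ and $\varepsilon=0$ or $1$,
\[
\gamma(s,\sgn^\varepsilon)=i^\varepsilon\,\frac{\Gamma_\R(1-s+\varepsilon)}{\Gamma_\R(s+\varepsilon)},\qquad
\gamma(s,D_\kappa)=i^{\kappa+1}\,\frac{\Gamma_\C(1-s+\frac\kappa2)}{\Gamma_\C(s+\frac\kappa2)} .
\]
We denote by $\gamma^*$ the first non-zero Taylor coefficient at $s=0$. For $\sigma\in\{1,\sgn\}$ and $u$ real, set $\Th(\sigma,u)=|\tanh\frac{\pi u}2|^{\sigma(-1)}$. Then
\begin{equation}\label{moduli}
|\gamma(iu,\sigma)|^2=\frac{|u|}{2\pi}\Th(\sigma,u),\qquad |\gamma(iu,D_\kappa)|=\frac{|\frac\kappa2+iu|}{2\pi},
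\end{equation}
so that $|\gamma^*(1)|=\hf$ and $|\gamma^*(\sgn)|=\frac1\pi$.

Let $\W(\pi)$ be the smooth Whittaker model of $\pi$ relative to $(N_M,\psi)$. We shall use three known facts.

\medskip
\noindent\textbf{(A)} \emph{The norm defined by}
\[
\|w\|^2=\int_{(N_M\cap G_{2p-1})\backslash G_{2p-1}}|w(\mathrm{diag}(x,1))|^2\,dx
\]
\emph{is $M$-invariant on $\W(\pi)$} \cite{Ba}. \emph{Every smooth $\psi$-equivariant function on $G_{2p-1}$, with compact support modulo the unipotent subgroup, is the restriction of an element of $\W(\pi)$} \cite{Ja}.
\medskip

For $f\in C_c^\infty(M)$ and a continuous linear form $\alpha$ on $\W(\pi)$, define the smooth vector $T_f\alpha\in\W(\pi)$ by
\[
(T_f\alpha,w)=\int_Mf(x)\,\overline{\alpha(\pi(x)w)}\,dx .
\]
The map $f\mapsto T_f\alpha$ intertwines right translation with $\pi$. With $f^*(x)=\overline{f(x^{-1})}$,
\begin{equation}\label{Tf}
\alpha'(T_{f_1*f_2^*}\alpha)=(T_{f_1}\alpha,T_{f_2}\alpha'),\qquad \overline{\alpha'(T_f\alpha)}=\alpha(T_{f^*}\alpha').
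\end{equation}
Denoting by $\mathrm{ev}_x$ the evaluation at $x$, set
\[
K_f(x,y)=\int_{N_M}f(x^{-1}uy)\,\overline{\psi(u)}\,du,\qquad K_{f,\pi}(x,y)=(T_f\,\mathrm{ev}_x)(y).
\]
For $x\in N_M\,\mathrm{diag}(a_1,\dots,a_{2p})\,O(2p)$ with $a_i>0$, set $t_i=a_i/a_{i+1}$ if $i<2p$, $t_{2p}=a_{2p}$, and
\[
\Xi(x)=\Xi_{\epsilon,R}(x)=\prod_{i\le 2p}a_i^{\,p+\hf-i}\,(t_i+t_i^{-1})^\epsilon\ \prod_{i<2p}(1+t_i)^{-R}.
\]

\medskip
\noindent\textbf{(B)} \emph{For all $\epsilon,R>0$, $\sup|w|/\Xi$ is a continuous norm on $\W(\pi)$. For every derivative $\partial$, of any order, with respect to $r$,}
\begin{equation}\label{gauge}
|\partial K_{f,\pi}(x,y)|\le C\,(1+|\pi|)^{-R}\,\Xi(x)\,\Xi(y),
\end{equation}
\emph{uniformly for $f$ in a bounded subset of $C_c^\infty(M)$. One has $K_f=\int K_{f,\pi}\,d\mu(\pi)$. The Plancherel measure $\mu$ is carried by the $\pi$ with distinct factors, and is given there, in the local coordinates $r_j$, by}
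\[
d\mu(\pi)=|\gamma^*(\pi\otimes\pi^\vee)|\,\prod_j\frac{dr_j}{2\pi}.
\]
This is contained in \cite[\S\S2.4, 2.13, 2.14]{BP}, especially Proposition 2.14.2. See also \cite{HII} for the density, and \cite[\S4]{LM} for the normalization of the scalar product.
\medskip

For $z\in\C$, let $\chi_z(h)=|h'|^z|h''|^{-z}\eta(h'')$, a character of $L$. For $\Phi\in\mathcal S(\R^p)$ and $e_p=(0,\dots,0,1)$, set
\begin{align*}
Z(s,z,w,\Phi)&=\int_{N_L\backslash L}w(h)\,\chi_z(h)\,\Phi(e_ph'')\,|h''|^s\,dh,\\
\beta_z(w)&=\int_{B_M}w(b)\,\chi_z(b)\,db .
\end{align*}
The second integral may equally be taken over $G_p\times G_{p-1}$ modulo its upper unipotent subgroup, since $B_M$ is open and of full measure in this quotient.

Replace $w$ by $\Xi$, and use Iwasawa coordinates. In the first integral, apart from $\pm\epsilon$, the exponent of $t_i$ near $0$ is $\lfloor i/2\rfloor\Re s$ if $i$ is even, and $\lfloor i/2\rfloor\Re s+\hf+\Re z$ if $i$ is odd. The second integral corresponds to $s=1$ and $t_{2p}=1$. Thus, for $\Re s>0$ and $\Re z>-\hf$, both integrals converge absolutely and locally uniformly on $\Xi_{\epsilon,R}$, if $\epsilon$ is small and $R$ is large. Together with \eqref{gauge}, this justifies the interchanges of these integrals with spectral ones made below.

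Set $\widetilde w(x)=w(w_0\,{}^tx^{-1})$, where $w_0$ is the antidiagonal permutation matrix. This operation preserves the class of functions bounded by a multiple of every $\Xi_{\epsilon,R}$. Fourier transforms on vector spaces are taken with the kernel $e^{2i\pi\langle\cdot,\cdot\rangle}$.

\medskip
\noindent\textbf{(C)} \cite[Theorem 1.1]{JLS} \emph{For $\pi$ tempered, $w\in\W(\pi)$, $z\in i\R$ and $0<s<1$,}
\[
Z(1-s,-z,\widetilde w,\widehat\Phi)=\gamma(\tfrac12+z,\pi)\,\gamma(s,\wedge^2\pi\otimes\eta)\,Z(s,z,w,\Phi).
\]

\medskip
We now go back to $G$. Let $Q=U\cdot(G_m\times M)$ be the upper parabolic subgroup of type $(m,2p)$, and $\overline U$ the transpose of its unipotent radical $U$.

\begin{definition}
Let $\Pi$ be the representation of $G$ unitarily induced from the representation $|\cdot|^{-i\tau}\otimes\pi$ of $Q$. We realize it on the space $\W(\Pi)$ of smooth functions $W$ on $G$ such that
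\[
W(uag)=|a|^{p-i\tau}\,W(g)\qquad(u\in U,\ a\in G_m),
\]
and such that $W_g(x)=|x|^{m/2}W(xg)$, $x\in M$, defines a smooth map $g\mapsto W_g$ with values in $\W(\pi)$. We set
\begin{equation}\label{defl}
\|W\|^2=\int_{\overline U}\|W_{\bar u}\|^2\,d\bar u,\qquad \ell_\pi(W)=\int_BW(b)\,\overline{\chi(b)}\,db .
\end{equation}
\end{definition}

The representation $\Pi$ is irreducible \cite{Vo}. Its Langlands parameter is the sum of those of its two factors, so it determines $\pi$.

\begin{lemma}\label{ell}
The integral $\ell_\pi$ converges absolutely, and is a non-zero continuous linear form. With $z_0=\frac m2+i\tau$,
\begin{equation}\label{closed}
\ell_\pi(W)=\int_{\overline U_H}\beta_{z_0}(W_{\bar u})\,d\bar u=\int_{(Q\cap H')\backslash H'}\beta_{z_0}(W_h)\,\overline{\chi(h)}\,dh .
\end{equation}
Moreover, $\int_B|W|\,db\le C\sup_{k\in H'\cap O(n)}\sup_M|W_k|/\Xi$ for suitable $\epsilon,R$, with $C$ independent of $\pi$.
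\end{lemma}

\begin{proof}
Write $b=b_0\bar u$ with $b_0\in B_M$ and $\bar u\in\overline U_H$. Then $db=|b_0'|^m\,db_0\,d\bar u$, which gives the first equality. In $\beta_{z_0}$, one integrates over the whole first factor of $L$. Therefore $\beta_{z_0}(W_h)\overline{\chi(h)}$ transforms under $Q\cap H'$ by the modulus character, which is $|a|^p|x|^{-m}$ on $(a,x)\in G_m\times G_p$. This gives the second equality. The same computation applies to absolute values, and $H'\cap O(n)$ is transitive on $(Q\cap H')\backslash H'$, whence the estimate. Finally, $\beta_{z_0}\ne0$ by (A), and $W_{\bar u}$ may be any product $\phi(\bar u)w$ with $\phi\in C_c^\infty(\overline U)$.
\end{proof}

\section{A singular limit: the origin of the spectral measure}

Call a block \emph{symplectic} if it is a $D_\kappa$ with $\sgn^{\kappa+1}=\eta$.

\begin{definition}
The set $\T$ consists of the classes of representations of $M$ of the form
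\begin{equation}\label{T}
\pi=\prod_{j=1}^a\big(\sigma_j[r_j]\times\eta\sigma_j[-r_j]\big)\times D_{\kappa_1}\times\dots\times D_{\kappa_b},
\end{equation}
where the $D_{\kappa_i}$ are symplectic and the $2a+b$ factors are pairwise inequivalent. The $r_j$, unique up to order and signs, are local coordinates on $\T$. Each class being counted once, set
\begin{equation}\label{nu}
d\nu(\pi)=2^{-b}\,|\gamma^*(\Sym^2\pi\otimes\eta)|\,\prod_{j=1}^a\frac{dr_j}{2\pi}.
\end{equation}
\end{definition}

This measure is elementary. Suppose that $\sigma_j$ is a character for $j\le a_1$, in which case we put $k_j=0$, and that $\sigma_j=D_{k_j}$ for $j>a_1$. Let $\Lambda_1,\dots,\Lambda_p$ be the numbers $ir_j$ $(j\le a_1)$, $ir_j\pm\frac{k_j}2$ $(j>a_1)$ and $\frac{\kappa_1}2,\dots,\frac{\kappa_b}2$. Then
\begin{multline}\label{elementary}
d\nu=\frac{2^{-a_1}}{(2\pi)^{p(p+1)}}\ \Big|\prod_i2\Lambda_i\prod_{i<j}(\Lambda_i^2-\Lambda_j^2)\Big|\ \prod_{j\le a}\Th(\eta\sgn^{k_j},2r_j)\\
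\times\prod_{i<j\le a_1}\Th(\sigma_i\sigma_j,r_i-r_j)\,\Th(\eta\sigma_i\sigma_j,r_i+r_j)\ dr_1\cdots dr_a .
\end{multline}
To see this, decompose $\Sym^2\pi\otimes\eta$ as the Lie algebra of $Sp(2p,\C)$, and apply \eqref{moduli}. Each of the $p^2$ positive roots $\alpha$ contributes $|\alpha(\Lambda)|/2\pi$, with a factor $\Th$ when its root line is stable under the Weil group. The Cartan subalgebra contributes $2^{-a_1}(2\pi)^{a_1-a}\pi^{-b}$.

Now consider an arbitrary sheet $(\sigma_1,\dots,\sigma_l)$. Two indices $i\neq j$ are \emph{linked} if $\sigma_j=\eta\sigma_i$. A \emph{system} $\E$ is a family of disjoint sets $E$, each of which is a linked pair or a singleton $\{j\}$ with $\sigma_j$ symplectic. It is \emph{complete} if it covers $\{1,\dots,l\}$. Given variables $\zeta_j$, set $\zeta_E=\sum_{j\in E}d_j\zeta_j$.

\begin{lemma}\label{pf}
There are polynomials $P_\E$ such that
\[
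\frac{\prod_{i<j,\ \sigma_i=\sigma_j}(\zeta_i-\zeta_j)^2}{\prod_{i<j\ \mathrm{linked}}(\zeta_i+\zeta_j)\ \prod_{\sigma_j\ \mathrm{symplectic}}\zeta_j}=\sum_\E\frac{P_\E(\zeta)}{\prod_{E\in\E}\zeta_E},
\]
and such that, in every complete system which occurs, the singletons carry distinct blocks.
\end{lemma}

\begin{proof}
The left-hand side is a product over the orbits of $\sigma\mapsto\eta\sigma$, so we may consider one orbit at a time.

Suppose that the orbit has two elements, with variables $x_1,\dots,x_k$ and $y_1,\dots,y_{k'}$, $k\ge k'$. By the Cauchy--Vandermonde identity, the quotient
\[
\prod_{i<i'}(x_i-x_{i'})\prod_{j<j'}(y_j-y_{j'})\Big/\prod_{i,j}(x_i+y_j)
\]
is, up to sign, the determinant with rows $\big(\frac1{x_i+y_1},\dots,\frac1{x_i+y_{k'}},1,x_i,\dots,x_i^{k-k'-1}\big)$. It suffices to expand this determinant.

Suppose that the orbit has one element. Schur's identity reads
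\[
\prod_{i<j}\frac{\zeta_i-\zeta_j}{\zeta_i+\zeta_j}=\mathrm{Pf}\Big(\frac{\zeta_i-\zeta_j}{\zeta_i+\zeta_j}\Big),
\]
where a variable equal to $0$ is adjoined if the number of variables is odd. The expansion of the Pfaffian is a sum over matchings, each of which misses at most one index. This settles the non-symplectic case. In the symplectic case, use for each matched pair the second factor $\zeta_i-\zeta_j$ of the numerator, and write
\[
\frac{(\zeta_i-\zeta_j)^2}{\zeta_i\zeta_j(\zeta_i+\zeta_j)}=\frac1{\zeta_i}+\frac1{\zeta_j}-\frac4{\zeta_i+\zeta_j}.
\]
Each of the first two terms leaves an index uncovered. In a complete system, therefore, only the unmatched index can be a singleton.
\end{proof}

Let $\mu'$ be the measure $4\pi\,\delta(\sum d_jr_j)\,d\mu$, restricted to the sheets on which $-1\in M$ acts by $\eta(-1)^p$. It is carried by the representations with central character $\eta^p$.

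\begin{proposition}\label{limit}
There is a Borel function $\vartheta$ of modulus one on $\T$ with the following property. If $(\Psi_s)_{0\le s\le1/4}$ is a bounded family of Schwartz functions, and $\Psi_s\to\Psi_0$ pointwise as $s\to0$, then
\[
\lim_{s\to0^+}\ s\int\frac{\Psi_s(\pi)\,d\mu'(\pi)}{\gamma(s,\wedge^2\pi\otimes\eta)}=\frac2p\int_\T\vartheta\,\Psi_0\,d\nu .
\]
\end{proposition}

\begin{proof}
We begin with a model. Let $c_1,\dots,c_k>0$ have sum $p$, and let $\phi_s\to\phi_0$ in the Schwartz space of the hyperplane $\sum u_j=0$ of $\R^k$. Then
\begin{equation}\label{model}
\lim_{s\to0^+}\ s\int\frac{\phi_s(u)\,\delta(\sum u_j)}{\prod_j(c_js+iu_j)}\,du=\frac{(2\pi)^{k-1}}p\,\phi_0(0).
\end{equation}
Indeed, the integral equals $\int_{\R_+^k}e^{-s\langle c,y\rangle}\phi_s^\sharp(y)\,dy$, where
\[
\phi_s^\sharp(y)=\int\phi_s(u)\,\delta(\textstyle\sum u_j)\,e^{-i\langle u,y\rangle}\,du
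\]
is a Schwartz function on $\R^k/\R\mathbf 1$, with $\mathbf 1=(1,\dots,1)$. Write $y=y'+t\mathbf 1$ with $\min y'_j=0$ and $t>0$. The integral over $t$ gives $1/ps$. As $y'$ runs through a section of $\R^k/\R\mathbf 1$, Fourier inversion gives \eqref{model}. The same argument bounds the expression, uniformly in $s$, by a Schwartz seminorm of $\phi_s$.

On a given sheet, put $\zeta_j=\frac s2+ir_j$. The parameter $\sigma_i\otimes\sigma_j\otimes\eta$ contains the trivial character, once, exactly when $i$ and $j$ are linked. The parameter $\wedge^2\sigma_j\otimes\eta$ contains it exactly when $\sigma_j$ is symplectic. By Stirling's formula, $\zeta/\gamma(\zeta,1)$ and the functions $1/\gamma(\zeta,\sigma)$, for blocks $\sigma\ne1$, are holomorphic for $|\Re\zeta|\le\frac13$, with polynomial growth in $\zeta$ and $\kappa$. By \eqref{moduli}, the density of $\mu$ is $\prod_{i<j,\,\sigma_i=\sigma_j}(r_i-r_j)^2$ times a moderate function. Our integrand is therefore the rational function of Lemma \ref{pf}, times a bounded family of Schwartz functions. Only finitely many rational functions occur, so the estimates which follow can be summed over the sheets.

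We have $\zeta_E=c_Es+iu_E$, with $c_E=\hf\sum_{j\in E}d_j$ and $u_E=\sum_{j\in E}d_jr_j$. If $\E$ is not complete, the $u_E$ are independent linear forms on the hyperplane $\sum d_jr_j=0$. The corresponding integral is $O(|\log s|^{2p})$, and does not contribute to the limit. If $\E$ is complete, \eqref{model} applies, and gives the integral of $\Psi_0$ against a moderate density on the subspace where all the $u_E$ vanish. Since the singletons carry distinct blocks, almost every point of this subspace lies in $\T$. Thus the limit exists, and is the integral of $\Psi_0$ against a fixed complex measure carried by $\T$.

To identify this measure, take $\Psi_s$ independent of $s$ and supported near a point \eqref{T} of $\T$. Its factors being distinct, the $2a+b$ variables $r_j$ are coordinates on the tempered dual near this point, and
\[
\gamma(s,\wedge^2\pi\otimes\eta)=g(s,r)\prod_{\mathrm{pairs}}(\zeta_i+\zeta_j)\prod_{\mathrm{singletons}}2\zeta_j .
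\]
Here the pairs and singletons are those of \eqref{T}. The function $g$ is smooth and non-zero, and $g(0,r)=\gamma^*(\wedge^2\pi\otimes\eta)$ on $\T$. For a pair $E$, one has $dr_i\,dr_j/(\zeta_i+\zeta_j)=dr_i\,du_E/\zeta_E$. For a singleton, $dr_j/2\zeta_j=du_E/2\zeta_E$. By \eqref{model}, the density of our measure, with respect to the $a$ remaining variables, is
\[
4\pi\cdot\frac{2^{-b}}{(2\pi)^{2a+b}}\cdot\frac{(2\pi)^{a+b-1}}p\cdot\frac{|\gamma^*(\pi\otimes\pi^\vee)|}{\gamma^*(\wedge^2\pi\otimes\eta)} .
\]
On $\T$, one has $\pi\otimes\pi^\vee=(\wedge^2\pi\oplus\Sym^2\pi)\otimes\eta$. The modulus of this density is thus $\frac2p$ times the density \eqref{nu}.
\end{proof}

\section{The decomposition: continuous, discrete and mixed parts}

We start with the pair $(M,L)$, which is the case of equal blocks, but we allow a non-unitary character. Let $\mathcal C_z$ be the space of smooth functions $\varphi$ on $M$, compactly supported modulo $L$, such that $\varphi(hx)=\overline{\chi_z(h)}\,\varphi(x)$ for $h\in L$. Define $W_\varphi$ as in \eqref{WF}, by an integral over $N_L\backslash N_M$.

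\begin{proposition}\label{equal}
Let $\Re z>-\hf$. For every $\pi\in\T$,
\begin{equation}\label{equiv}
\beta_z(\pi(h)w)=\chi_z(h)^{-1}\beta_z(w)\qquad(h\in L,\ w\in\W(\pi)).
\end{equation}
For $\varphi\in\mathcal C_z$, define $\widehat\varphi(\pi)\in\W(\pi)$ by $(\widehat\varphi(\pi),w)=\int_{L\backslash M}\varphi(x)\,\overline{\beta_z(\pi(x)w)}\,dx$. Then
\begin{equation}\label{expand}
W_\varphi=\int_\T\widehat\varphi(\pi)\,d\nu(\pi),\qquad |\widehat\varphi(\pi)|\le C\,(1+|\pi|)^{-R}\,\Xi_{\epsilon,R},
\end{equation}
pointwise on $M$. The estimate holds for all $\epsilon,R$, uniformly on bounded subsets of $\mathcal C_z$.
\end{proposition}

\begin{proof}
For $f\in C_c^\infty(M)$, set $\varphi_f(x)=\int_Lf(h^{-1}x)\,\overline{\chi_z(h)}\,dh$. Every $\varphi\in\mathcal C_z$ is of this form, $f$ being the product of $\varphi$ by a cut-off function. One has
\begin{equation}\label{period}
W_{\varphi_f}(y)=\int_{N_L\backslash L}K_f(h,y)\,\overline{\chi_z(h)}\,dh,
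\end{equation}
and the integrand has compact support since $N_ML$ is closed. Until the last step, we assume that $z\in i\R$, and write $\beta=\beta_z$.

\smallskip
\emph{The residue.} Fix $y$. By \eqref{Tf}, the function $w_\pi=\overline{K_{f,\pi}(\cdot,y)}$ lies in $\W(\pi)$, and $\alpha(w_\pi)=\overline{(T_f\alpha)(y)}$ for every continuous linear form $\alpha$. By (B) and Fourier inversion on the centre,
\[
w(x):=\int_{\R^\times}\overline{K_f(cx,y)}\,\eta(c)^p\,\frac{dc}{|c|}=\int w_\pi(x)\,d\mu'(\pi).
\]
Let $\Phi(0)=1$. As $s\to0^+$, $s\int\Phi(cv)|c|^{ps-1}dc$ tends to $\frac2p$, locally uniformly in $v\ne0$. Hence, by \eqref{period}, $sZ(s,z,w,\Phi)$ tends to $\frac2p\,\overline{W_{\varphi_f}(y)}$. On the other hand, (C) gives
\[
Z(s,z,w,\Phi)=\int\frac{\Psi_s(\pi)\,d\mu'(\pi)}{\gamma(s,\wedge^2\pi\otimes\eta)},\qquad
\Psi_s(\pi)=\frac{Z(1-s,-z,\widetilde w_\pi,\widehat\Phi)}{\gamma(\frac12+z,\pi)} .
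\]
The function $\gamma(\hf+z,\pi)$ is moderate and of modulus one. By \eqref{gauge}, Proposition \ref{limit} applies, and $\overline{W_{\varphi_f}(y)}=\int_\T\vartheta\,\Psi_0\,d\nu$.

Let $h_v\in L$ differ from the identity only in the last row of its second factor, which is $v\in\R^p$. Almost every point of $N_L\backslash L$ is uniquely represented by a product $h=bh_v$ with $b\in B_M$, and $|h''|\,dh=db\,dv$. Therefore
\[
Z(1,-z,\widetilde w_\pi,\widehat\Phi)=\int_{\R^p}\widehat\Phi(v)\int_{B_M}\widetilde w_\pi(bh_v)\,\overline{\chi_z(bh_v)}\,db\,dv .
\]
Let $\widehat\Phi\ge0$, of integral $1$, have a support which shrinks to $e_p$. Dominated convergence gives
\begin{equation}\label{alpha}
W_{\varphi_f}=\int_\T T_f\alpha\ d\nu,\qquad\text{where}\quad\alpha(w)=\frac{\vartheta(\pi)}{\gamma(\frac12+z,\pi)}\ \overline{\beta(w^*)} .
\end{equation}
Here $w^*=\overline{\widetilde w}$. Since $\overline{\pi^\vee}\simeq\pi$, the map $w\mapsto w^*$ is an antilinear involution of $\W(\pi)$.

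\smallskip
\emph{Positivity.} By \eqref{alpha} and \eqref{gauge}, $W_{\varphi_f}$ is integrable on $B_M$. Lemma \ref{unfold}, applied to $(M,L)$, gives $\varphi_f(1)=\int_\T\beta(T_f\alpha)\,d\nu$. Replacing $f$ by $f*f^*$, we get
\begin{equation}\label{pos}
\|\varphi_f\|^2=\int_\T(T_f\alpha,T_f\beta)\,d\nu .
\end{equation}
By \eqref{Tf} and \eqref{gauge}, the sections $T_f\alpha$ and $T_f\beta$ are square integrable. Let $\mathcal V$ be the closure of the set of the pairs $T_f\alpha\oplus T_f\beta$ in $\int^\oplus(\pi\oplus\pi)\,d\nu$. It is $M$-invariant, and the two components of any of its elements have a non-negative scalar product.

The group $M$ is of type I, and the $\pi$ are irreducible and pairwise inequivalent. Multiplication by the indicator of a Borel subset of $\T$ therefore belongs to the von Neumann algebra generated by $M$, and preserves $\mathcal V$. It follows that the integrand of \eqref{pos} is non-negative almost everywhere. Using a countable dense set of functions $f$, we see that, for almost every $\pi$, it is non-negative for all $f$.

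Fix such a $\pi$. The closure of the set of the $T_f\alpha\oplus T_f\beta$ in $\pi\oplus\pi$ is an invariant subspace. It is proper, since it contains no $v\oplus(-v)$ with $v\neq0$. As $\beta\ne0$, Schur's lemma gives $\alpha=c\beta$, with $c\ge0$. Then $|\beta(w^*)|=c\,|\beta(w)|$ for all $w$, and $w^{**}=w$ forces $c=1$. Thus $\alpha=\beta$ almost everywhere, that is,
\begin{equation}\label{beta}
W_{\varphi_f}=\int_\T T_f\beta_z\ d\nu,\qquad\|\varphi_f\|^2=\int_\T\|T_f\beta_z\|^2\,d\nu .
\end{equation}

Given $h\in L$ and $f_0\in C_c^\infty(M)$, take $f(x)=f_0(hx)-\overline{\chi_z(h)}f_0(x)$. Then $\varphi_f=0$, so $T_f\beta_z=0$ almost everywhere. Now $(T_f\beta_z)(y)$ is continuous in $\pi$, and $\nu$ has a positive density on each stratum of $\T$. Hence $T_f\beta_z=0$ for every $\pi\in\T$, which is \eqref{equiv}.

\smallskip
\emph{Continuation.} Both sides of \eqref{equiv} are holomorphic for $\Re z>-\hf$. For fixed $f$, both sides of the first identity in \eqref{beta} are antiholomorphic there, by \eqref{period} and \eqref{gauge}. These two identities thus hold in the whole half-plane. Finally, \eqref{equiv} shows that $\widehat{\varphi_f}(\pi)=T_f\beta_z$, and the estimate follows from \eqref{gauge}.
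\end{proof}

We come to the main theorem. Recall that $\ell_\pi$ and the norm of $\W(\Pi)$ are given by \eqref{defl}, and $\nu$ by \eqref{nu} or \eqref{elementary}.

\begin{theorem}\label{main}
Let $1\le p\le q$, $\tau\in\R$ and $\eta\in\{1,\sgn\}$. For every $\pi\in\T$ and $h\in H$, one has $\ell_\pi\circ\Pi(h)=\chi(h)\,\ell_\pi$. For $F\in C_c^\infty(X,\chi)$, define $\widehat F(\pi)\in\W(\Pi)$ by
\[
(\widehat F(\pi),W)=\int_XF(g)\,\overline{\ell_\pi(\Pi(g)W)}\,dg\qquad(W\in\W(\Pi)).
\]
Then, the integrals being absolutely convergent,
\begin{equation}\label{planch}
F(g)=\int_\T\ell_\pi\big(\Pi(g)\widehat F(\pi)\big)\,d\nu(\pi),\qquad
\|F\|^2=\int_\T\|\widehat F(\pi)\|^2\,d\nu(\pi).
\end{equation}
The map $F\mapsto\widehat F$ extends to a unitary $G$-isomorphism
\[
L^2(X,\chi)\ \simeq\ \int_\T^\oplus\Pi\ d\nu(\pi),
\]
and this decomposition is multiplicity free.
\end{theorem}

\begin{proof}
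Let $z_0=\frac m2+i\tau$ and $W\in\W(\Pi)$. By \eqref{equiv}, the function $g\mapsto\beta_{z_0}(W_g)$ transforms on the left under the whole of $Q_H$ by $\chi$ times the modulus character of $Q_H$. We may thus rewrite \eqref{closed} as
\[
\ell_\pi(W)=\int_{Q_H\backslash H}\beta_{z_0}(W_h)\,\overline{\chi(h)}\,dh,
\]
which proves the first assertion.

For $g\in G$ and $x\in M$, set
\[
\varphi_g(x)=|x|^{m/2}\int_{U_H\backslash U}F(uxg)\,du .
\]
Since $H/Q_H$ is compact, $HQ$ is closed, so that $\varphi_g$ has compact support modulo $L$, locally uniformly in $g$. The quotient $U_H\backslash U$ is the space of $m\times p$ matrices with columns indexed by $I$. A change of variables gives
\[
\varphi_g(hx)=|h'|^{m/2}|h''|^{-m/2}\chi(h)\,\varphi_g(x)\qquad(h\in L),
\]
that is, $\varphi_g\in\mathcal C_{z_0}$. In the same way, for $u\in U$, $a\in G_m$ and $x_0\in M$,
\[
\varphi_{uax_0g}(x)=|a|^{p-i\tau}\,|x_0|^{-m/2}\,\varphi_g(xx_0).
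\]
Consequently, there is an element $V^\pi$ of $\W(\Pi)$ such that $V^\pi_g=\widehat{\varphi_g}(\pi)$.

We claim that $V^\pi=\widehat F(\pi)$. The function $F(g)\,\overline{\beta_{z_0}(W_g)}$ is a compactly supported density on $Q_H\backslash G$. Integrating it first along $Q_H\backslash H$, we find $(\widehat F(\pi),W)$. Integrating it first along $Q_H\backslash Q$, we find
\[
\int_{\overline U}\int_{L\backslash M}\int_{U_H\backslash U}F(ux\bar u)\,\overline{\beta_{z_0}(W_{x\bar u})}\,|x|^m\,du\,dx\,d\bar u .
\]
Since $W_{x\bar u}=|x|^{-m/2}\pi(x)W_{\bar u}$, this equals $\int_{\overline U}(\widehat{\varphi_{\bar u}}(\pi),W_{\bar u})\,d\bar u=(V^\pi,W)$. The claim is proved.

Next, $|x|^{m/2}W_F(xg)=W_{\varphi_g}(x)$, so that \eqref{expand} yields
\begin{equation}\label{WFexp}
W_F=\int_\T\widehat F(\pi)\,d\nu(\pi).
\end{equation}
By the estimates in \eqref{expand} and Lemma \ref{ell}, $\int_B|\widehat F(\pi)|\,db$ decreases faster than every power of $1+|\pi|$. We may therefore integrate \eqref{WFexp} against $\overline\chi$ over $B$. Lemma \ref{unfold} gives the inversion formula at $g=1$. Applied to the translates of $F$, this gives it everywhere, with bounds locally uniform in $g$. Multiplying by $\overline{F(g)}$ and integrating over $X$, we obtain the norm formula.

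The map $F\mapsto\widehat F$ thus extends to an equivariant isometry, whose image is a closed invariant subspace of the direct integral. The representations $\Pi$ are irreducible and pairwise inequivalent. The orthogonal complement of the image is therefore the integral over some Borel subset of $\T$. At almost every point of this subset, $\widehat F(\pi)=0$ for a countable dense set of functions $F$, whence $\ell_\pi=0$. By Lemma \ref{ell}, the subset is negligible.
\end{proof}

\begin{corollary}
The discrete part of $L^2(X,\chi)$ is the sum of the representations $\Pi$ for which $\pi=D_{\kappa_1}\times\dots\times D_{\kappa_p}$, with $\kappa_1>\dots>\kappa_p\ge1$, the $\kappa_i$ being all odd if $\eta=1$ and all even if $\eta=\sgn$. For $W\in\W(\Pi)$,
\[
\int_X|\ell_\pi(\Pi(g)W)|^2\,dg=\frac{(2\pi)^{p(p+1)}}{\prod_i\kappa_i\ \prod_{i<j}\frac14(\kappa_i^2-\kappa_j^2)}\ \|W\|^2 .
\]
\end{corollary}

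\begin{proof}
These $\pi$ are the atoms of $\nu$, and their masses are given by \eqref{elementary}. By the definition of $\widehat F$, the adjoint of $F\mapsto\widehat F$ takes the section equal to $W/\nu(\{\pi\})$ at $\pi$, and to $0$ elsewhere, to the function $g\mapsto\ell_\pi(\Pi(g)W)$. This adjoint is an isometry.
\end{proof}

\noindent\textbf{Remark.} Let $p=1$ and $\chi=1$. Then $\T$ consists of the $D_\kappa$ with $\kappa$ odd, of mass $\kappa/4\pi^2$, and of the two half-lines $\sigma[r]\times\sigma[-r]$, $r>0$, $\sigma\in\{1,\sgn\}$. On the latter,
\[
d\nu=\frac{r\tanh\pi r}{\pi}\ \frac{dr}{4\pi}=\mathcal H^{-2}\,\frac{dr}{4\pi},
\]
and $dr/4\pi$ is the measure of Mellin inversion on $\R^\times$. The following formal dictionary with \cite{PU}, which is not used in any proof, provides a check on the constants. For $F=\mathcal A\Phi$, the function $W_F$ is the Jacquet integral of a partial Fourier transform of $\Phi$, and this integral is isometric on each Mellin component. If $W^{(r)}$ is the image of the component of parameter $r$, then \eqref{WFexp} gives $\widehat F=\mathcal H^2\,(W^{(r)}+W^{(-r)})$. When the two terms agree, \eqref{planch} becomes $\|\mathcal A\Phi\|^2=2\|\mathcal H\Phi\|^2$.

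\section{Standard and antistandard symbols on the Grassmannian}

In this section $\chi=1$. Write $|t|_\varepsilon^z=|t|^z(\sgn t)^\varepsilon$. We shall use the functional equation of Godement and Jacquet \cite{GJ}; its connection with linear periods goes back to Friedberg and Jacquet \cite{FJ}. Let $c$ be a coefficient of an irreducible admissible representation $\rho$ of $G_l$. Let $\Phi$ be a Schwartz function on $l\times l$ matrices, the Fourier transform of which is taken for the pairing $\mathrm{tr}(xy)$. Then, for $\omega=|\cdot|_\varepsilon^z$, in the sense of meromorphic continuation in $z$,
\begin{equation}\label{GJ}
\int_{G_l}\widehat\Phi(g)\,c(g^{-1})\,\omega(g)^{-1}\,dg=\gamma(\tfrac{l+1}2,\rho\otimes\omega)\int_{G_l}\Phi(g)\,c(g)\,\omega(g)\,|g|^l\,dg .
\end{equation}
When $\rho$ is trivial, the factor is $\Gamma_l(\omega)=\prod_{j=1}^l\gamma(j,\omega)$.

The rows of $g$ and the columns of $g^{-1}$ indexed by $I$ span two $p$-planes. This embeds $X$ as the open orbit in a product of two Grassmannians. Take affine coordinates $(x,\xi)$, which are matrices of sizes $p\times q$ and $q\times p$. The invariant measure is then $|\Delta|^{-n}\,dx\,d\xi$, with $\Delta(x,\xi)=\det(1+x\xi)$. Let $A_\omega$ be the Knapp--Stein operator with kernel $\omega(\Delta)$, from either Grassmannian to the other. On smooth sections, it is defined by analytic continuation from $\Re z>0$, and its poles lie at real values of $z$.

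Fix a real $\lambda\ne0$, and set
\[
\omega_0=|\cdot|_\varepsilon^{-\frac n2-i\lambda},\qquad C=\Gamma_p(\overline{\omega_0}),\qquad\theta=C\,A_{\overline{\omega_0}} .
\]
Let $\phi$ be a Schwartz function on $p\times n$ matrices. By \eqref{GJ} for the trivial representation of $G_p$, the operator $\theta$ takes the homogeneous component $\int_{G_p}\phi(a\,\cdot)\,|a|_\varepsilon^{n/2+i\lambda}\,da$ to the component of parameter $-\lambda$ of $\widehat\phi$. Since $A_{\overline{\omega_0}}^*=A_{\omega_0}$, Fourier inversion shows that $\theta$ is unitary. Following the definition given in \cite{PU} for $p=1$, we set
\begin{align*}
(\Op(F)u)(x)&=\overline C\int F(x,\xi)\,\omega_0(\Delta(x,\xi))\,(\theta u)(\xi)\,d\xi,\\
(\theta\Op^\vee(F)u)(\xi)&=C\int F(x,\xi)\,\overline{\omega_0}(\Delta(x,\xi))\,u(x)\,dx .
\end{align*}
Both maps are covariant, and are $|C|$ times isometries from $L^2(X)$ onto the Hilbert--Schmidt operators. The equation $\Op^\vee(F)=\Op(J_{\lambda,\varepsilon}F)$ thus defines a unitary operator $J_{\lambda,\varepsilon}$ on $L^2(X)$ which commutes with $G$. This is the Berezin transform.

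\begin{theorem}
For almost every $\pi\in\T$, and in particular at every atom, $J_{\lambda,\varepsilon}$ acts on the component $\Pi$ of $L^2(X)$ by the scalar
\[
\frac{\overline{\Gamma_p(\omega_0)}}{\Gamma_p(\omega_0)}\ \gamma(\tfrac12-i\lambda,\pi\otimes\sgn^\varepsilon).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{main}, $J_{\lambda,\varepsilon}$ acts by some scalar $J(\pi)$. Composing the kernels, we find $J_{\lambda,\varepsilon}F=|C|^2\,\mathcal J_{\omega_0}F$ for $F\in C_c^\infty(X)$, where
\[
\mathcal J_\omega F=\omega(\Delta)^{-1}\,(A_\omega\otimes A_\omega)\big(\omega(\Delta)^{-1}|\Delta|^{-n}F\big).
\]
This is an element of $C^\infty(X)$ which depends holomorphically on $z\notin\R$. For $\Re z>0$, its kernel is $\omega$ applied to a cross-ratio of four values of $\Delta$. In terms of the group,
\[
(\mathcal J_\omega F)(g_1)=\int_X\Omega(g_1g_2^{-1})\,F(g_2)\,dg_2,\qquad\Omega(g)=\omega\Big(\frac{\det g_{I'I'}\,\det g_{II}}{\det g}\Big),
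\]
where we have used Jacobi's identity $\det(g^{-1})_{II}=\det g_{I'I'}/\det g$.

Take $\Phi_0\in C_c^\infty(G)$ and $\Phi=\det(\partial)^{n+1}\Phi_0$, so that $\widehat\Phi$ is a Schwartz function times $\det^{n+1}$. Set
\[
f(g)=\Phi(g)\,\omega(g)\,|g|^n,\qquad f'(g)=\widehat\Phi(g^{-1})\,\omega(g).
\]
Then $f\in C_c^\infty(G)$, and $f'\in L^1(G)$ for $\Re z<1$. The restriction of $\widehat\Phi$ to the Lie algebra of $H$ is the Fourier transform of the direct image of $\Phi$ under $g\mapsto(g_{I'I'},g_{II})$. Applying \eqref{GJ} to the trivial representations of $G_q$ and $G_p$, we get, for $0<\Re z<1$,
\[
\int_Hf'(h)\,dh=\Gamma_p(\omega)\,\Gamma_q(\omega)\int_Gf(g)\,\Omega(g)\,dg .
\]
The map $f\mapsto f'$ commutes with left and right translations. Apply the last identity to $g\mapsto f(g_1^{-1}gg_2)$, multiply by $F(g_2)$, and integrate over $g_2\in X$. Denoting by $\varrho$ the action of $G$ by right translations, we obtain
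\[
\varrho(f')F=\Gamma_p(\omega)\,\Gamma_q(\omega)\,\varrho(f)\,\mathcal J_\omega F .
\]
By analytic continuation, this pointwise identity holds at $\omega=\omega_0$, where it becomes an identity between bounded operators on $L^2(X)$. On the other hand, \eqref{GJ} gives $\Pi(f')=\gamma(\frac{n+1}2,\Pi\otimes\omega_0)\,\Pi(f)$. Hence, for almost every $\pi$ such that $\Pi(f)\ne0$,
\begin{equation}\label{Jpi}
\Gamma_p(\omega_0)\,\Gamma_q(\omega_0)\,J(\pi)=|C|^2\,\gamma(\tfrac{n+1}2,\Pi\otimes\omega_0).
\end{equation}

Let $(\Lambda'_1,\dots,\Lambda'_n)$ be the infinitesimal character of $\Pi$, and let $c$ be a non-zero smooth coefficient of $\Pi$. By Capelli's identity, $\det(g)^{n+1}\det(\partial)^{n+1}$ multiplies $c\,\omega_0$ by
\[
\prod_{k=1}^n\prod_{j=0}^n\big(\Lambda'_k-\tfrac12-i\lambda-j\big).
\]
The imaginary parts of the $\Lambda_k'$ are $0$ or $\pm r_j$. Since $\lambda\ne0$, this product is non-zero almost everywhere on $\T$. Where it is non-zero, an integration by parts shows that $\Pi(f)\ne0$ for some $\Phi_0$ in a fixed countable dense set. So \eqref{Jpi} holds almost everywhere.

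Finally, $|C|=|\Gamma_p(\omega_0)|$, and multiplicativity gives
\[
\gamma(\tfrac{n+1}2,\Pi\otimes\omega_0)=\frac{\Gamma_q(\omega_0)}{\Gamma_p(\omega_0)}\ \gamma(\tfrac12-i\lambda,\pi\otimes\sgn^\varepsilon).
\]
Inserting this in \eqref{Jpi} completes the proof.
\end{proof}

\noindent\textbf{Remark.} For $p=1$ and $\pi=\sgn^\delta[r]\times\sgn^\delta[-r]$, this scalar is the product of four ratios of Gamma functions in \cite[Corollary 2.4]{PU}, including the sign $(-1)^\delta$.

\end{document}
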